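\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\T{\mathbb{T}}
\renewcommand\P{\mathbb{P}}
\newcommand\eps{\varepsilon}
\newcommand\cE{\mathcal{E}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\Int}{int}
\newcommand\Nst{N_{\mathrm{stab}}}

\begin{document}

\title[The sharp threshold for packing stability]{Flags of positive genus and the sharp threshold \\ for symplectic packing stability}
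\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{symplectic packing, packing stability, ellipsoid embedding, Okounkov body, shaking}

\begin{abstract}
We extend Biran's explicit threshold for packing stability from dimension four to every dimension. If a closed symplectic $2n$-manifold $(M,\omega)$ carries a flag of hypersurfaces dual to $d[\omega]$ which ends in a surface of positive genus, then it is fully packed by $r$ equal balls for every $r\geq d^n\int_M\omega^n$. This follows from a more general embedding theorem for ellipsoids. The threshold is sharp in every dimension: the stability number of a projective manifold which is covered by lines and has positive sectional genus is equal to its degree. In the proof, the holonomy along a handle of the surface is used to shear the Okounkov simplex of the flag by arbitrary real amounts.
\end{abstract}

\maketitle

\section{Introduction}

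Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$, and put $\vol(M):=\int_M\omega^n$. One says that $M$ is \emph{fully packed} by $r$ equal balls if disjoint symplectic images of $r$ balls of the same size can cover an arbitrarily large proportion of its volume. The \emph{stability number} $\Nst(M)$ is the least positive integer $N$ such that this happens for all $r\geq N$. The subject goes back to Gromov \cite{Gr} and to McDuff--Polterovich \cite{MP}, who related it to Nagata's conjecture.

In dimension four, Biran \cite[Theorem 1]{B1} proved that $\Nst(M)$ is finite when $[\omega]$ is rational, with an explicit threshold. If $d[\omega]$ is Poincar\'e dual to a connected symplectic surface of positive genus, then full packings exist for all $r\geq d^2\vol(M)$. Strycharz-Szemberg and Szemberg \cite[Conjecture 2.1]{SS} conjectured the same threshold for the maximality of multipoint Seshadri constants on algebraic surfaces.

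\medskip

In higher dimensions, Buse--Hind \cite{BH1,BH2} proved that $\Nst(M)$ is finite for rational $[\omega]$, by combining four-dimensional ellipsoid embeddings with a construction of Opshtein \cite{O1}. For a projective manifold $X$ with an ample line bundle $L$, finiteness also follows from the recent theorem of OpenAI \cite{OA1,OA2} that multipoint Seshadri constants are eventually maximal. In the explicit form given by Ito \cite[Theorem 1.1]{I}, it yields
$$
\Nst(X)\leq 2^n d^nL^n
$$
when $dL$ is base point free and $X\not\simeq\P^n$. This leaves the question of whether Biran's threshold itself is valid in all dimensions. The purpose of this paper is to show that it is.

\medskip

A \emph{polarizing flag of type $(d_1,\ldots,d_{n-1})$} is a chain
$$
M=Y_0\supseteq Y_1\supseteq\cdots\supseteq Y_{n-1}
$$
of closed connected symplectic submanifolds, where $Y_i$ has codimension two in $Y_{i-1}$ and is Poincar\'e dual there to $d_i[\omega]$ with $d_i>0$. Its \emph{genus} is the genus of the surface $Y_{n-1}$. We write $E(a_1,\ldots,a_n)$ for the open ellipsoid with areas $a_1,\ldots,a_n$, and $U\preceq M$ if every compact subset of $U$ has a neighborhood which embeds symplectically in $M$.

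\begin{theoremalpha}[=Theorem \ref{main}]\label{thmA}
Let $n\geq2$, and suppose that $M$ has a polarizing flag of type $(d_1,\ldots,d_{n-1})$ and genus $g\geq1$. If $a_i\leq 1/d_i$ for $1\leq i\leq n-1$, then
$$
E(a_1,\ldots,a_n)\preceq M\quad\text{if and only if}\quad a_1\cdots a_n\leq\vol(M).
$$
More generally, volume is the only obstruction for a finite disjoint union of such ellipsoids in which at most $g$ different vectors $(a_1,\ldots,a_{n-1})$ occur.
\end{theoremalpha}

The case of one ellipsoid with $a_i=1/d_i$ for all $i<n$ needs no assumption on the genus, and is the construction of Opshtein used in \cite{BH2}. The content of Theorem \ref{thmA} is that a single handle allows all of these $n-1$ areas to be decreased independently, with no loss of volume. For equal balls, we obtain the following.

\begin{theoremalpha}[=Corollary \ref{threshold}]\label{thmB}
If $M$ has a polarizing flag of type $(d,\ldots,d)$ and positive genus, then $M$ is fully packed by $r$ equal balls for every $r\geq d^n\vol(M)$. In particular, let $X$ be a smooth projective variety of dimension $n\geq 2$ with a K\"ahler form in $c_1(L)$. If $dL$ is base point free and has positive sectional genus, then
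$$
\Nst(X)\leq d^nL^n.
$$
\end{theoremalpha}

For $n=2$ this is Biran's theorem, and the proof below uses neither Seiberg--Witten theory nor inflation. The next result shows that the bound is optimal in every dimension.

\begin{theoremalpha}[=Theorem \ref{lines}]\label{thmC}
Let $X\subseteq\P^N$ be a smooth projective variety of dimension $n\geq2$ and degree $v$, with the Fubini--Study form giving area one to lines. Suppose that $X$ is covered by lines and has positive sectional genus. Then:
\begin{enumerate}
\item[$(1)$] For $0<a\leq b$, we have $E(a,\ldots,a,b)\preceq X$ if and only if $a\leq1$ and $a^{n-1}b\leq v$.
\item[$(2)$] The supremum of the proportion of $X$ filled by $r$ equal balls is $\min\{1,r/v\}$. In particular, $\Nst(X)=v$.
\end{enumerate}
\end{theoremalpha}

We point out what is not proved here. Our results are symplectic, and they do not settle the algebraic conjecture of \cite{SS}. In fact, the algebraic counterpart of Theorem \ref{thmB} is false for every $n\geq3$ (see Example \ref{cubic}). We also do not decide whether the bound $g$ on the number of shapes in Theorem \ref{thmA} can be removed.

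\medskip

The proof has three steps. First, we embed in $M$ an ellipsoid bundle over $Y_{n-1}$ of full volume, following Biran \cite{B2} and Opshtein \cite{O1,O2}. Second, we observe that the part of this bundle over a nonseparating annulus contains a toric manifold whose moment simplex can be sheared by arbitrary \emph{real} amounts, by a change of connection. Third, we turn a suitably sheared simplex into the simplex of the required ellipsoid by Blaschke shakings.

The idea of tuning a real parameter so that shakings produce a prescribed simplex comes from \cite{OA1,OA2}, as explained in \cite{I}. There the parameter is the weight of a valuation at a node. Here one handle supplies $n-1$ parameters at once. The symplectic realization of a shaking uses the standard devices of Traynor \cite{T} and Schlenk \cite{S}, and shears were used in a similar spirit by Latschev--McDuff--Schlenk \cite{LMS}. For other constructions of symplectic embeddings from Okounkov bodies, see Kaveh \cite{Ka} and Witt Nystr\"om \cite{WN}.

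\medskip

Section \ref{prelim} collects conventions and the results that we quote. Section \ref{shaking} deals with shakings, and Section \ref{bundles} with ellipsoid bundles. Theorems \ref{thmA} and \ref{thmB} are proved in Section \ref{packing}, and Theorem \ref{thmC} in Section \ref{sharp}.

\section{Preliminaries}\label{prelim}

\subsection{Conventions}
We put $\T:=\R/\Z$. On $\C$ we use the coordinates $y=\pi|z|^2$ and $\varphi=\arg(z)/2\pi\in\T$, so that the standard form is $dy\wedge d\varphi$. For positive numbers $a_1,\ldots,a_n$, we let
\begin{align*}
E(a_1,\ldots,a_n)&:=\Big\{z\in\C^n \;\Big|\; \sum_i \pi|z_i|^2/a_i<1\Big\},\\
\Delta(a_1,\ldots,a_n)&:=\conv\{0,a_1e_1,\ldots,a_ne_n\}\subseteq\R^n.
\end{align*}
With our normalization, $\vol(E(a_1,\ldots,a_n))=a_1\cdots a_n$. The ball of capacity $a$ is $E(a,\ldots,a)$.

The relation $\preceq$ is used only between symplectic manifolds of the same dimension. It is transitive and compatible with disjoint unions, and $U\preceq V$ implies $\vol(U)\leq\vol(V)$. Pullbacks of forms under bundle projections are omitted from the notation. For Moser's argument and the symplectic neighborhood theorem, we refer to \cite[Chapter 3]{MS}.

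\subsection{Toric manifolds over convex bodies}
For a convex body $P\subseteq\R^n$, we set
$$
X_P:=\Big(\Int(P)\times\T^n,\ \sum_i dp_i\wedge d\theta_i\Big).
$$
We need the following standard fact about the plane. It is proved by sending concentric circles to nested loops which approximate rectangles.

\begin{lemma}[{see \cite{T}, \cite[Sections 3.1 and 5.3]{S}}]\label{disc}
For all $A,\eps>0$, there is a smooth embedding
$$
(u,\psi)\colon\{z\in\C\mid \pi|z|^2<A\}\longrightarrow(0,\infty)\times(0,1)
$$
such that $du\wedge d\psi$ is the standard form and $u(z)<\pi|z|^2+\eps$.
\end{lemma}

\begin{lemma}[Traynor]\label{traynor}
We have $E(a_1,\ldots,a_n)\preceq X_{\Delta(a_1,\ldots,a_n)}$.
\end{lemma}

\begin{proof}
A compact subset of the ellipsoid lies in $\{\sum\pi|z_i|^2/a_i<1-\delta\}$ for some $\delta>0$. Apply Lemma \ref{disc} in each coordinate, with $\eps\sum 1/a_i<\delta$.
\end{proof}

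\subsection{Gromov width}
The \emph{Gromov width} of $M$ is the supremum of the capacities of the balls which embed symplectically in $M$. The following upper bound is needed only in Section \ref{sharp}. It combines Gromov's argument \cite{Gr} with the nonvanishing of a Gromov--Witten invariant with a point constraint, due to Koll\'ar \cite{Ko} and Ruan \cite{R}.

\begin{theorem}[see also \cite{BC}]\label{width}
Let $X$ be a uniruled smooth projective variety with a K\"ahler form in $c_1(L)$. Then the Gromov width of $X$ is at most the least $L$-degree of a rational curve through a very general point of $X$.
\end{theorem}

\section{Shakings and symplectic embeddings}\label{shaking}

The aim of this section is to find the simplices whose toric manifolds are filled by given ellipsoids (Proposition \ref{tuned}).

Let $P\subseteq\R^n$ be a convex body, and fix an index $k$. Write points of $\R^n$ as $(x,y)$, where $y$ is the $k$-th coordinate and $x\in\R^{n-1}$ consists of the others. Then
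$$
P=\{(x,y)\mid x\in\Pi,\ f_-(x)\leq y\leq f_+(x)\}
$$
for a convex body $\Pi$, a convex function $f_-$ and a concave function $f_+$. The \emph{shaking} of $P$ along $e_k$ is the convex body
$$
\sh_k(P):=\{(x,y)\mid x\in\Pi,\ 0\leq y\leq f_+(x)-f_-(x)\}.
$$

\begin{lemma}\label{shake}
We have $X_{\sh_k(P)}\preceq X_P$.
\end{lemma}

\begin{proof}
Let $U$ be an open set with compact closure in $\Int(\sh_k(P))$. Choose $\eps>0$ such that $y+2\eps<f_+(x)-f_-(x)$ on $U$. As $f_-$ is continuous on $\Int(\Pi)$, there is a smooth function $c$ on $\Int(\Pi)$ with $f_-<c<f_-+\eps$.

Let $\theta\in\T^{n-1}$ and $\varphi\in\T$ be the angles conjugate to $x$ and $y$. Take $(u,\psi)$ from Lemma \ref{disc} with $A$ large, and evaluate it at $z=\sqrt{y/\pi}\,e^{2\pi i\varphi}$. Since $\psi$ is real valued, we can define a map on $U\times\T^n$ by
$$
F(x,y,\theta,\varphi):=\big(x,\ c(x)+u,\ \theta-\psi\nabla c(x),\ \psi\big).
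$$
We have $f_-(x)<c(x)+u<f_-(x)+y+2\eps<f_+(x)$, so $F$ takes values in $X_P$. The image of a point determines $x$, then $u$ and $\psi\in(0,1)$, hence $(y,\varphi)$, and finally $\theta$. Thus $F$ is injective. Using $\sum_i dx_i\wedge d(\partial_ic)=0$, we find that the pullback of the symplectic form is
$$
\sum_i dx_i\wedge d\theta_i-dc\wedge d\psi+d(c+u)\wedge d\psi=\sum_i dx_i\wedge d\theta_i+dy\wedge d\varphi.
$$
Hence $F$ is a symplectic embedding.
\end{proof}

For $h\in\R_{>0}^{n-1}$, $\ell>0$ and $t\in\R^{n-1}$, we define the \emph{sheared simplex}
$$
S(h,\ell;t):=\conv\{0,\ \ell e_n,\ h_1e_1+t_1e_n,\ \ldots,\ h_{n-1}e_{n-1}+t_{n-1}e_n\}.
$$
Its chord in the direction $e_n$ over $(y_1,\ldots,y_{n-1})$ has length $\ell(1-\sum y_i/h_i)$. Therefore
\begin{equation}\label{lastshake}
\sh_n(S(h,\ell;t))=\Delta(h_1,\ldots,h_{n-1},\ell).
\end{equation}

\begin{proposition}\label{tuned}
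Let $a,h\in\R_{>0}^{n-1}$ satisfy $a_i\leq h_i$ for all $i$, and let $\ell>0$. Put
$$
t_0:=\ell\quad\text{and}\quad t_i:=t_{i-1}h_i/a_i\quad\text{for }1\leq i\leq n-1,
$$
and let $S:=S(h,\ell;(t_1,\ldots,t_{n-1}))$. If $b_1,\ldots,b_s$ are positive numbers with sum $t_{n-1}$, then
$$
\bigsqcup_{j=1}^s E(a_1,\ldots,a_{n-1},b_j)\preceq X_S.
$$
\end{proposition}

\begin{proof}
Note that $t_0\leq t_1\leq\cdots\leq t_{n-1}$. For $0\leq k\leq n-1$, let $S_k$ be the simplex with vertices
$$
0,\qquad t_ke_n,\qquad a_ie_i+t_{i-1}e_n\ \ (1\leq i\leq k),\qquad h_ie_i+t_ie_n\ \ (k<i<n).
$$
Then $S_0=S$. We claim that $\sh_k(S_{k-1})=S_k$ for $1\leq k\leq n-1$.

First consider the triangles
\begin{align*}
T&:=\conv\{0,\ t_{k-1}e_n,\ h_ke_k+t_ke_n\},\\
T'&:=\conv\{0,\ t_ke_n,\ a_ke_k+t_{k-1}e_n\}.
\end{align*}
If $a_k=h_k$, they coincide and are unchanged by shaking along $e_k$. Otherwise, the length of the chord of $T$ in the direction $e_k$ over $pe_n$ is an affine function of $p$ on each of $[0,t_{k-1}]$ and $[t_{k-1},t_k]$. It vanishes at $0$ and $t_k$, and it equals $h_kt_{k-1}/t_k=a_k$ at $t_{k-1}$. In both cases, $T'$ is the shaking of $T$ along $e_k$.

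The remaining vertices $v_i$ ($i\neq k,n$) are common to $S_{k-1}$ and $S_k$, and each $v_i$ is the sum of a positive multiple of $e_i$ and a multiple of $e_n$. Fixing all coordinates other than the $k$-th and the $n$-th therefore cuts out of $S_{k-1}$ a slice of the form
$$
\sum_i\lambda_iv_i+\Big(1-\sum_i\lambda_i\Big)T,
$$
and cuts out of $S_k$ the same slice with $T'$ in place of $T$. Since the $k$-th coordinate of every $v_i$ is zero, the claim follows.

By Lemma \ref{shake}, we obtain $X_{S_{n-1}}\preceq X_S$. Now divide the edge of $S_{n-1}$ from $0$ to $t_{n-1}e_n$ into segments of lengths $b_1,\ldots,b_s$, and join each of them to the other $n-1$ vertices. This gives $s$ simplices with disjoint interiors. By \eqref{lastshake}, the shaking of the $j$-th one along $e_n$ is $\Delta(a_1,\ldots,a_{n-1},b_j)$. We conclude by Lemmas \ref{shake} and \ref{traynor}.
\end{proof}

\section{Ellipsoid bundles associated to flags}\label{bundles}

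In this section, we show that a flag of positive genus provides all the sheared simplices needed in Proposition \ref{tuned}.

\begin{definition}
Let $(Y,\omega_Y)$ be a closed symplectic manifold, and let $d_1,\ldots,d_m>0$. Let $N_1,\ldots,N_m$ be Hermitian line bundles on $Y$, and let $\xi_i$ generate the action of $\T$ on $N_i$. Suppose that $N_i$ has a unitary connection whose connection form $\alpha_i$, defined off the zero section, satisfies
$$
\alpha_i(\xi_i)=1\quad\text{and}\quad d\alpha_i=-d_i\omega_Y.
$$
Put $y_i:=\pi|z_i|^2$ and $H:=1-\sum d_iy_i$. The forms $y_i\alpha_i$ are smooth on $\bigoplus N_i$. An \emph{ellipsoid bundle of type $(d_1,\ldots,d_m)$} over $Y$ is the manifold $\cE:=\{H>0\}\subseteq\bigoplus N_i$ with the symplectic form
$$
\Omega:=\omega_Y+d\Big(\sum_i y_i\alpha_i\Big)=H\omega_Y+\sum_i dy_i\wedge\alpha_i.
$$
\end{definition}

Since $\iota_{\xi_i}\Omega=-dy_i$, every vector field $V$ on $\cE$ satisfies
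\begin{equation}\label{moment}
dy_i(V)=(\iota_V\Omega)(\xi_i).
\end{equation}

\subsection{Existence}
The next lemma is due to Biran \cite{B2} in the K\"ahler case and to Opshtein \cite{O2} in general. We recall the argument.

\begin{lemma}\label{discbundle}
Let $Y\subseteq M$ be a closed symplectic submanifold of codimension two which is Poincar\'e dual to $k[\omega]$, where $k>0$. Then the inclusion of $Y$ extends to a symplectic embedding of an ellipsoid bundle of type $(k)$ over $Y$.
\end{lemma}

\begin{proof}
The normal bundle of $Y$ has real first Chern class $k[\omega|_Y]$, so it gives an ellipsoid bundle $(\cE,\Omega)$ of type $(k)$. Off the zero section, we have $\Omega=d\lambda_0$ with $\lambda_0:=(y-1/k)\alpha$. By the symplectic neighborhood theorem, we may identify neighborhoods of $Y$ in $\cE$ and in $M$.

Let $\rho(y)$ be a cutoff function supported in this neighborhood and equal to $1$ near $y=0$. The form $d(\rho\lambda_0)$ extends to a smooth closed form on $M$ whose integral over each normal fiber is $1/k$. Its class is thus $1/k$ times the dual of $Y$, which is $[\omega]$. Hence $\omega=d(\rho\lambda_0)+d\mu$ for a $1$-form $\mu$ on $M$. The form $\mu$ is closed near $Y$. After subtracting an exact form, we may assume that on some $U=\{y<\delta\}$ we have $\rho=1$ and $\mu$ is the pullback of a closed form $\beta$ on $Y$.

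The primitives $\rho\lambda_0+\mu$ on $M\setminus Y$ and $\lambda_0+\beta$ on $\cE\setminus Y$ now agree on $U\setminus Y$. Let $\Psi^t$ and $\Phi^t$ be the flows of their Liouville vector fields. By \eqref{moment}, we have $\dot y=y-1/k$ along $\Phi^t$. Hence every trajectory of $\Phi^t$ enters $U$ in forward time, and stays in $U$ until it reaches $Y$. The flow $\Psi^t$ exists for all $t\leq0$, because $M$ is compact and backward trajectories in $U$ move away from $Y$.

For $q\in\cE\setminus Y$, choose $t\geq0$ with $\Phi^t(q)\in U\setminus Y$, and set $j(q):=\Psi^{-t}(\Phi^t(q))$. This does not depend on $t$, and it is the identity on $U\setminus Y$, so it extends over $Y$. It is symplectic, since both flows multiply the symplectic form by $e^t$.

Finally, suppose that $j(q)=j(q')$, where $q,q'\notin Y$ and the chosen times are $t\leq t'$. The $\Psi$-trajectory of this point lies in $U\setminus Y$ between the times $t$ and $t'$, where the two flows agree. Thus $\Phi^{t'}(q)=\Phi^{t'}(q')$, and $q=q'$.
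\end{proof}

\begin{proposition}\label{flagbundle}
Let $Y_\bullet$ be a polarizing flag of type $(d_1,\ldots,d_{n-1})$ on $M$, and put $C:=Y_{n-1}$. Then the inclusion of $C$ extends to a symplectic embedding of an ellipsoid bundle of type $(d_1,\ldots,d_{n-1})$ over $C$.
\end{proposition}

\begin{proof}
We use induction on $n$. The case $n=2$ is Lemma \ref{discbundle}. For $n>2$, the manifold $Y_1$ contains an ellipsoid bundle $\cE'$ of type $(d_2,\ldots,d_{n-1})$ over $C$. We denote its fiber coordinates by $z_i'$, so that its form is
$$
\Omega'=\omega_C+d\eta,\qquad \eta:=\sum_{i\geq2}y_i'\alpha_i.
$$
By Lemma \ref{discbundle}, $M$ contains an ellipsoid bundle of type $(d_1)$ over $Y_1$, with line bundle $N$, connection form $\alpha$ and fiber coordinate $z_1$. Let $(N_1,\alpha_1)$ be the restriction of $(N,\alpha)$ to $C$.

We identify $N|_{\cE'}$ with the pullback of $N_1$ by parallel transport along the rays in the fibers of $\cE'$. Then $\alpha-\alpha_1+d_1\eta$ is the pullback of a $1$-form on $\cE'$. This form is closed, restricts to zero on $C$, and vanishes on the radial vector field. It is therefore zero by the homotopy formula. Thus, over $\cE'$, the symplectic form of the disc bundle is
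$$
\Omega'+d(y_1\alpha)=\omega_C+d\Big(y_1\alpha_1+(1-d_1y_1)\sum_{i\geq2}y_i'\alpha_i\Big).
$$
The substitution $z_i=\sqrt{1-d_1y_1}\,z_i'$ for $i\geq2$ preserves the forms $\alpha_i$, and it maps the domain $\{d_1y_1<1,\ \sum_{i\geq2}d_iy_i'<1\}$ onto $\{\sum_{i\geq1}d_iy_i<1\}$. This gives the required ellipsoid bundle.
\end{proof}

\subsection{Changing the holonomy}
The connections in Proposition \ref{flagbundle} are not under our control. The following observation shows that this does not matter.

\begin{lemma}\label{moser}
Let $(\cE,\Omega)$ be an ellipsoid bundle over $Y$, and let $\beta_1,\ldots,\beta_m$ be closed $1$-forms on $Y$. Replacing each $\alpha_i$ by $\alpha_i+\beta_i$ gives a symplectomorphic ellipsoid bundle.
\end{lemma}

\begin{proof}
The connections $\alpha_i+t\beta_i$ have the same curvature for all $t$. They define the symplectic forms $\Omega_t=\Omega+t\,d(\sum y_i\beta_i)$. Define $V_t$ by $\iota_{V_t}\Omega_t=-\sum y_i\beta_i$. Applying \eqref{moment} to $\Omega_t$, we get $dy_j(V_t)=0$ for every $j$. The common level sets of the $y_j$ are compact, so the flow of $V_t$ exists on all of $\cE$ for $0\leq t\leq1$. By Moser's argument, its time-one map pulls $\Omega_1$ back to $\Omega$.
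\end{proof}

\begin{proposition}\label{shears}
Let $\cE$ be an ellipsoid bundle of type $(d_1,\ldots,d_{n-1})$ over a closed connected surface $C$ of genus $g$, and put $h:=(1/d_1,\ldots,1/d_{n-1})$. Let $1\leq q\leq g$, and let $\ell_1,\ldots,\ell_q$ be positive numbers with $\sum\ell_j<\int_C\omega_C$. Then, for arbitrary $t^1,\ldots,t^q\in\R^{n-1}$, there is a symplectic embedding
$$
\bigsqcup_{j=1}^q X_{S(h,\ell_j;t^j)}\longrightarrow\cE.
$$
\end{proposition}

\begin{proof}
Choose disjoint closed annuli $A_j\simeq[0,\ell_j]\times\T$ in $C$ whose core circles are linearly independent in $H_1(C,\R)$, with positively oriented coordinates $(x,\theta)$. The forms $dx\wedge d\theta$ extend to an area form on $C$ of total area $\int_C\omega_C$. By Moser's theorem, after moving the annuli we may assume that $\omega_C=dx\wedge d\theta$ on each $A_j$.

Trivialize $N_i$ over $A_j$, with fiber angle $\varphi_i$. Since $d\alpha_i=-d_i\,dx\wedge d\theta$, there is a real number $c_{ij}$ such that
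\begin{equation}\label{gauge}
\alpha_i=d\varphi_i+(c_{ij}-d_ix)\,d\theta
\end{equation}
up to an exact form on $A_j$, which we absorb in the trivialization. As the core circles are independent, closed $1$-forms on $C$ can have arbitrary periods on them. By Lemma \ref{moser}, we may therefore prescribe all the numbers $c_{ij}$ in \eqref{gauge}. We take $c_{ij}=d_it^j_i$.

Consider the open set $W_j\subseteq\cE$ which lies over the interior of $A_j$ and on which all $y_i$ are positive. By \eqref{gauge}, on $W_j$ we have
$$
\Omega=\sum_i dy_i\wedge d\varphi_i+dp\wedge d\theta,\qquad\text{where } p:=xH(y)+\sum_i c_{ij}y_i.
$$
For fixed $y$, as $x$ runs through $(0,\ell_j)$, the coordinate $p$ runs once through the open interval of length $\ell_jH(y)$ which starts at $\sum_i t^j_iy_i/h_i$. This is the open chord of $S(h,\ell_j;t^j)$ over $y$. Hence $(y,p,\varphi,\theta)$ identifies $W_j$ with $X_{S(h,\ell_j;t^j)}$. The sets $W_j$ are disjoint, and we are done.
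\end{proof}

\begin{remark}
For a complete intersection flag on a projective manifold, the simplex $\Delta(1/d_1,\ldots,1/d_{n-1},L\cdot C)$ is the Okounkov body of $L$ (see \cite[Example 3.1]{I} for the case of equal $d_i$). Proposition \ref{shears} says that, in positive genus, every real shear of this body along its last axis is also a symplectic model of $X$, up to an arbitrarily small loss of volume.
\end{remark}

\section{Packing by ellipsoids and by equal balls}\label{packing}

We now prove Theorem \ref{thmA} as Theorem \ref{main}, and Theorem \ref{thmB} as Corollary \ref{threshold}.

\begin{theorem}\label{main}
Let $M$ be a closed connected symplectic manifold of dimension $2n\geq4$ with a polarizing flag of type $(d_1,\ldots,d_{n-1})$ and genus $g\geq1$. Let $U$ be a finite disjoint union of ellipsoids $E(a_1,\ldots,a_n)$, each of which satisfies $a_i\leq1/d_i$ for $i<n$. Assume that at most $g$ different vectors $(a_1,\ldots,a_{n-1})$ occur. Then $U\preceq M$ if and only if $\vol(U)\leq\vol(M)$.
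\end{theorem}

\begin{proof}
The volume inequality is clearly necessary. For the converse, note that a given compact subset of $U$ is still contained in $U$ after a small decrease of the last area of each ellipsoid. We may thus assume that $\vol(U)<\vol(M)$.

Put $C:=Y_{n-1}$ and $h_i:=1/d_i$. By Poincar\'e duality at each step of the flag,
$$
\int_C\omega=d_1\cdots d_{n-1}\vol(M).
$$
Write $U=U_1\sqcup\cdots\sqcup U_q$ with $q\leq g$, where the ellipsoids in $U_j$ have the same vector $a^j=(a^j_1,\ldots,a^j_{n-1})$. Set
$$
\ell_j:=d_1\cdots d_{n-1}\vol(U_j),
$$
so that $\sum\ell_j<\int_C\omega$. Let $t^j\in\R^{n-1}$ be the vector attached to $a^j$, $h$ and $\ell_j$ in Proposition \ref{tuned}. Its last entry is
$$
t^j_{n-1}=\ell_j\prod_{i<n}\frac{h_i}{a^j_i}=\frac{\vol(U_j)}{a^j_1\cdots a^j_{n-1}},
$$
which is the sum of the last areas of the ellipsoids in $U_j$. Proposition \ref{tuned} therefore gives $U_j\preceq X_{S(h,\ell_j;t^j)}$. By Propositions \ref{flagbundle} and \ref{shears}, these $q$ toric manifolds embed disjointly in $M$. Hence $U\preceq M$.
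\end{proof}

\begin{corollary}\label{threshold}
Suppose that $M$ has a polarizing flag of type $(d,\ldots,d)$ and positive genus. Let $r\geq d^n\vol(M)$ be a real number, and put $w:=(\vol(M)/r)^{1/n}$. Then $E(w,\ldots,w,rw)\preceq M$. If $r$ is an integer, then $M$ is fully packed by $r$ equal balls.

In particular, let $X$ be a smooth projective variety of dimension $n\geq2$ with a K\"ahler form in $c_1(L)$. If $dL$ is base point free and has positive sectional genus, then $\Nst(X)\leq d^nL^n$.
\end{corollary}

\begin{proof}
The assumption on $r$ says that $w\leq1/d$. Apply Theorem \ref{main} to $E(w,\ldots,w,rw)$, and to the disjoint union of $r$ balls of capacity $w$. Both have volume $\vol(M)$.

In the projective case, $L$ is ample. By Bertini's theorem, successive general members of $|dL|$ cut out smooth connected subvarieties down to a curve. They form a polarizing flag of type $(d,\ldots,d)$, whose genus is the sectional genus of $dL$.
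\end{proof}

\section{Sharpness of the threshold}\label{sharp}

In this section, we prove Theorem \ref{thmC} and discuss the hypotheses through examples.

\begin{theorem}\label{lines}
Let $X\subseteq\P^N$ be a smooth projective variety of dimension $n\geq2$ and degree $v$, with the Fubini--Study form giving area one to lines. Suppose that $X$ is covered by lines and has positive sectional genus. Then:
\begin{enumerate}
\item[$(1)$] For $0<a\leq b$, we have $E(a,\ldots,a,b)\preceq X$ if and only if $a\leq1$ and $a^{n-1}b\leq v$.
\item[$(2)$] The supremum of the proportion of $X$ filled by $r$ equal balls is $\min\{1,r/v\}$. In particular, $\Nst(X)=v$.
\end{enumerate}
\end{theorem}

\begin{proof}
We have $\vol(X)=v$, and the Gromov width of $X$ is at most $1$ by Theorem \ref{width}. General linear sections give a polarizing flag of type $(1,\ldots,1)$ and positive genus.

The ellipsoid in $(1)$ contains the ball of capacity $a$, so the two inequalities are necessary. They are sufficient by Theorem \ref{main}.

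In the same way, the disjoint union $U$ of $r$ balls of capacity $a$ satisfies $U\preceq X$ if and only if $a\leq1$ and $ra^n\leq v$. The largest value of $ra^n/v$ under these conditions is $\min\{1,r/v\}$, which proves $(2)$.
\end{proof}

\begin{example}
Let $X\subseteq\P^{n+c}$ be a smooth complete intersection of multidegree $(k_1,\ldots,k_c)$ with all $k_i\geq2$, and suppose that
$$
2\leq\sum_i(k_i-1)\leq n-1.
$$
The right inequality implies that $X$ is covered by lines. By adjunction, the left inequality says that the sectional genus is positive. Thus $\Nst(X)=k_1\cdots k_c$. For instance, a smooth cubic hypersurface of any dimension $n\geq3$ has stability number exactly $3$, while \cite[Theorem 1.1]{I} gives the upper bound $3\cdot2^n$.
\end{example}

\begin{example}\label{cubic}
The packings in Theorem \ref{thmB} cannot always be obtained from Seshadri constants. Let $X\subseteq\P^{n+1}$ be a smooth cubic hypersurface with $n\geq3$, let $L$ be the hyperplane class, and let $4\leq r\leq n+1$. Any $r$ points of $X$ lie on a hyperplane section $D$. If $L-w\sum E_i$ is nef on the blow-up at these points, then intersecting its $(n-1)$-st power with the strict transform of $D$ gives $3-rw^{n-1}\geq0$. Hence
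$$
w\leq(3/r)^{1/(n-1)}<(3/r)^{1/n}.
$$
The $r$-point Seshadri constant is therefore submaximal for every choice of the points, although $X$ is fully packed by $r$ equal symplectic balls.
\end{example}

\begin{example}
The assumption on the genus cannot be dropped from Theorems \ref{thmA} and \ref{thmB}. Linear subspaces of $\P^n$ form a polarizing flag of type $(1,\ldots,1)$ and genus zero, and $\vol(\P^n)=1$. However, two disjoint equal balls in $\P^n$ have capacity at most $1/2$ by \cite{Gr,MP}. They fill at most the proportion $2^{1-n}$ of the volume.
\end{example}

\end{document}
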